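\documentclass[10pt,a4paper]{article}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\er}{\mathbb{R}}
\newcommand{\cee}{\mathbb{C}}
\newcommand{\zet}{\mathbb{Z}}
\newcommand{\err}{\mathcal{R}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\bpsi}{\boldsymbol{\psi}}
\newcommand{\pt}{\mathfrak{z}}
\renewcommand{\Re}{\mathrm{Re}\,}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ran}{ran}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{A Killip--Simon theorem for Nikishin systems\\ with arbitrary finite gap supports}
\author{Claude}
\date{Autonomous unpublished manuscript}

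\begin{document}
\maketitle

\begin{abstract}
Let $\sigma_1,\ldots,\sigma_p$ generate a Nikishin system and let $E_1,\ldots,E_p$ be finite unions of intervals. The
staircase multiple orthogonal polynomials of the system define a banded Hessenberg matrix $A$. The sets $E_k$ define a
torus of periodic or quasi-periodic matrices of the same shape, which reduces to the Chebyshev--Nikishin block Toeplitz
matrix when there are no gaps. We prove that the distances from the rows of $A$ to this torus are square summable if and
only if every $\sigma_k$ satisfies the Killip--Simon conditions on $E_k$. There is no restriction on the number or the
position of the gaps. We also show that the rate of approach to the torus is that of finitely many ordinary Jacobi
matrices, one for each interval, and we determine all systems for which it is exponential. For $p=1$ this gives a new
proof of the theorems of Damanik--Killip--Simon and of Yuditskii. The proof uses a conformal change of variable around
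each interval, a monotonicity formula for the Toda hierarchy, and a gluing argument on a Riemann surface.\smallskip

\textbf{AMS classification:} Primary 42C05; Secondary 41A21, 47B36.
\end{abstract}

\section{Introduction and statement of results}

\subsection{Nikishin system}

Fix $p\geq1$ and compact real intervals $\Delta_1,\ldots,\Delta_p$, any two consecutive ones being disjoint. For each
$k$, let $\sigma_k$ be a finite positive measure whose support is an infinite subset of $\Delta_k$. Write
$\widehat\sigma(z)=\int(z-x)^{-1}\ud\sigma(x)$ and, as in \cite{GRS},
$\ud\langle\sigma,\tau\rangle=\widehat\tau\ud\sigma$. The Nikishin system \cite{Nik} generated by these measures consists of
\[
\mu_1=\sigma_1,\qquad \mu_k=\langle\sigma_1,\ldots,\sigma_k\rangle:=\langle\sigma_1,\langle\sigma_2,\ldots,\sigma_k\rangle\rangle,
\quad k=2,\ldots,p.
\]
For $n\in\zet$ put $n_k=\lfloor (n+p-k)/p\rfloor$, so that $n_1\geq\cdots\geq n_p\geq n_1-1$ and $n_1+\cdots+n_p=n$.
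Nikishin systems are perfect \cite{FL}. Hence for $n\geq0$ there is exactly one monic polynomial $Q_n$ of degree $n$ with
\begin{equation}\label{ortho}
\int x^lQ_n(x)\ud\mu_k(x)=0,\qquad 0\leq l<n_k,\quad 1\leq k\leq p.
\end{equation}
These polynomials satisfy
\begin{equation}\label{rec}
zQ_n=Q_{n+1}+a_{n,n}Q_n+a_{n,n-1}Q_{n-1}+\cdots+a_{n,n-p}Q_{n-p}.
\end{equation}
For $n\geq p$ we call $\mathbf a_n=(a_{n,n},\ldots,a_{n,n-p})$ the $n$th row of the banded Hessenberg matrix $A=(a_{i,j})$.

If $\sigma_k'>0$ a.e.\ on $\Delta_k$ for all $k$, then the rows have limits of period $p$ \cite{ALR,AKLR}; see \cite{LL}
for measures with additional mass points. The limits form a block Toeplitz matrix. Delvaux, L\'opez and L\'opez
Lagomasino \cite{DLL} proved that its polynomials, the Chebyshev--Nikishin polynomials, again come from a Nikishin system.
So this matrix takes the place of the free Jacobi matrix. Strong asymptotics under Szeg\H{o}'s condition were obtained in
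\cite{Apt}, and for related systems in \cite{GL,ADY}.

These asymptotic results go from the measures to the polynomials. For $p=1$ there are theorems that go in both directions.
Killip and Simon \cite{KS} characterized the spectral measures of the Hilbert--Schmidt perturbations of the free Jacobi
matrix. Damanik, Killip and Simon \cite{DKS} did the same for periodic matrices with all gaps open, and Yuditskii
\cite{Yud} for every finite union of intervals. The last two proofs rest on a ``magic formula'' for self-adjoint
operators and on a matrix-valued sum rule. Our goal is the finite gap theorem for every $p$, where $A$ is no longer
self-adjoint and $p$ measures have to be recovered from it.

\subsection{The isospectral torus}

Let $E_k\subset\Delta_k$ be a non-empty finite union of disjoint non-degenerate compact intervals, called \emph{bands}.
A \emph{gap} of $E_k$ is a bounded component of $\er\setminus E_k$. Put $E_0=E_{p+1}=\emptyset$. Let $\err$ be the compact
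Riemann surface with sheets $\overline\cee\setminus(E_k\cup E_{k+1})$, $0\leq k\leq p$, where the sheets $k-1$ and $k$ are
glued crosswise along $E_k$. We denote by $z^{(k)}$ the point over $z$ on sheet $k$.

By the Riemann--Hurwitz formula, the genus $g$ of $\err$ is the total number of gaps. The two copies of the closure of a
gap of $E_k$ on the sheets $k-1$ and $k$ form a closed curve, called an \emph{oval}. Let $\mathcal D$ be the
$g$-dimensional torus of divisors that consist of one point on each oval. Put
\[
\mathfrak a_n=n\,\infty^{(0)}-\sum_{k=1}^pn_k\,\infty^{(k)},\qquad \mathfrak b=\sum_{k=1}^p\infty^{(k)}.
\]

\begin{proposition}\label{prop:torus}
For $D\in\mathcal D$ and $n\in\zet$ there is a unique meromorphic function $\psi_n=\psi_n(\cdot\,;D)$ on $\err$ with
$(\psi_n)\geq-D-\mathfrak a_n$ and $\psi_n\sim z^n$ at $\infty^{(0)}$. There are real numbers $b_{i,j}=b_{i,j}(D)$, with
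$b_{n,n-p}\neq0$, such that
\begin{equation}\label{recpsi}
z\psi_n=\psi_{n+1}+b_{n,n}\psi_n+\cdots+b_{n,n-p}\psi_{n-p},\qquad n\in\zet.
\end{equation}
\end{proposition}

This is the classical construction of finite gap difference operators \cite{vMM}; we prove it in
Section~\ref{sec:torus}. We write $\mathbf b_n(D)=(b_{n,n},\ldots,b_{n,n-p})$ and call the family of matrices
$(b_{i,j}(D))$ the \emph{isospectral torus}. By $|D-D'|$ we mean the distance, in a flat metric on the Jacobian of $\err$,
between the images of $D$ and $D'$ under the Abel map. As in \cite{DKS}, we measure the distance from $A$ to the torus by
\[
d_n=\inf_{D\in\mathcal D}\ \sum_{j\geq0}2^{-j}\,|\mathbf a_{n+j}-\mathbf b_{n+j}(D)|,\qquad n\geq p.
\]

\subsection{The Killip--Simon theorem}

We write $\sigma\in\mathrm{KS}(E)$ if $E$ is the set of accumulation points of $\supp\sigma$ and
\[
\int_E\log\sigma'(x)\,\dist(x,\er\setminus E)^{1/2}\ud x>-\infty,\qquad
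\sum_{t\in\supp\sigma\setminus E}\dist(t,E)^{3/2}<\infty .
\]
Here $\sigma'$ is the density of the absolutely continuous part. The singular part on $E$ is unrestricted.

\begin{theorem}\label{thm:main}
The following are equivalent.
\begin{enumerate}
\item[$(a)$] $\sigma_k\in\mathrm{KS}(E_k)$ for $k=1,\ldots,p$.
\item[$(b)$] $\sum_nd_n^2<\infty$.
\item[$(c)$] There is a sequence $D_n\in\mathcal D$ for which
\begin{equation}\label{eps}
\epsilon_n:=|D_{n+1}-D_n|+|\mathbf a_n-\mathbf b_n(D_n)|
\end{equation}
is square summable.
\end{enumerate}
\end{theorem}

Condition $(c)$ says that $A$ is a Hilbert--Schmidt perturbation of a finite gap matrix whose phase drifts with square
summable increments. If $g=0$, the torus is the single matrix studied in \cite{DLL}. If $g>0$, the torus consists of
quasi-periodic matrices, which are block Toeplitz in the case described in Remark~\ref{rem:periodic}. For $p=1$ we recover
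\cite[Theorem 1.5]{Yud} and the theorem of \cite{DKS}. We do not use those results. We use only the original theorem
of \cite{KS}: a measure with infinite compact support and Jacobi parameters $\alpha_j,\beta_j$ belongs to
$\mathrm{KS}([-2,2])$ if and only if
\begin{equation}\label{KS}
\sum_j\big(|\alpha_j-1|+|\beta_j|\big)^2<\infty .
\end{equation}

\subsection{The rate of approach to the torus}

In Section~\ref{sec:coord} we attach to each band $I$ a conformal map $w_I$, defined near $I$. It depends only on the
sets $E_k$, is real and increasing on the real line, and maps $I$ onto $[-2,2]$. Let $\mathcal E(r)$ be the interior of the
ellipse $\{\zeta+\zeta^{-1}:|\zeta|=r\}$, and put $\Omega_I(r)=w_I^{-1}(\mathcal E(r))$ for $r_0<r<1$, with $r_0$ as in
Section~\ref{sec:coord}. We call $r$ \emph{admissible} if $\partial\Omega_I(r)$ misses $\supp\sigma_k$ for all $k$ and all
bands $I\subset E_k$. For such an $r$, the \emph{band measure} $\nu_I$ is the image under $w_I$ of $w_I'\,\sigma_k$
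restricted to $\Omega_I(r)$. Put
\[
\mathsf k_j=\sum_I\big(|\alpha_j(\nu_I)-1|+|\beta_j(\nu_I)|\big),
\]
where the sum runs over the bands of all the sets $E_k$. For two sequences we write $u\preceq v$ if there are $C,c>0$
such that
\[
\sum_{n\geq N}u_n^2\leq C\sum_{n\geq cN}v_n^2+Ce^{-cN}\qquad\text{for all large }N.
\]
This relation is transitive, and $\sum_j\vartheta^{|n-j|}u_j\preceq u_n$ if $u$ is bounded and $0<\vartheta<1$.

\begin{theorem}\label{thm:rate}
Suppose that the conditions of Theorem~\ref{thm:main} hold and that $r$ is admissible. Then $d\preceq\mathsf k$ and
$\mathsf k\preceq d$. In particular, for every $t\geq0$,
\[
\sum_nn^td_n^2<\infty\quad\Longleftrightarrow\quad\sum_jj^t\,\mathsf k_j^2<\infty .
\]
\end{theorem}

The measures $\nu_I$ do not interact with each other. So results for a single interval can be carried over to Nikishin
systems. The following analogue of the Nevai--Totik theorem \cite{NT} is an example.

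\begin{corollary}\label{cor:exp}
The sequence $d_n$ decays exponentially if and only if, for each $k$, the set $\supp\sigma_k\setminus E_k$ is finite and on
each band $[a,b]$ of $E_k$
\[
\ud\sigma_k(x)=(x-a)^{\pm1/2}(b-x)^{\pm1/2}\,\varphi(x)\ud x,
\]
for some choice of the two signs and some $\varphi$ that is positive and real analytic on $[a,b]$.
\end{corollary}

\subsection{About the proof}

In the variable $w_I$, the zeros that lie near $I$ are distributed according to the arcsine law. We therefore compare the
Nikishin problem of degree $n$, near $I$, with the ordinary orthogonal polynomials of degree $m$ for a measure
$e^U\nu_I$. The analytic function $U$ and the degree $m$ carry the influence of all the other bands. Outside the Szeg\H{o}
class $U$ need not stay bounded as $n\to\infty$, but it varies slowly. The main tool, Proposition~\ref{prop:mono}, shows
that the sum \eqref{KS} can be evaluated along any slowly varying path $(U,m)$.

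Some ingredients come from elsewhere. We use the Riemann--Hilbert method of \cite{FIK,DZ}. Comparing orthogonal
polynomials on a contour around the support appears in \cite{DT}, and fixed point arguments for Nikishin systems appear in
\cite{Apt,GL}. Energy estimates with a moving cutoff are familiar from the stability theory of solitons, see \cite{Miz} for
the Toda lattice; compare also the local conservation laws in \cite{HKV}.

\subsection{Outline of the paper}

Section~\ref{sec:surface} treats the surface $\err$ and the torus. Section~\ref{sec:jacobi} is about a single Jacobi
matrix. The implications $(a)\Rightarrow(c)$ and $(c)\Rightarrow(a)$ are proved in Sections~\ref{sec:direct} and
\ref{sec:inverse}, and Section~\ref{sec:end} completes the proofs. The letters $C,c$ denote positive constants, and
$u\asymp v$ means $cv\leq u\leq Cv$.

\section{The Riemann surface and the isospectral torus}\label{sec:surface}

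\subsection{Coordinates near the bands}\label{sec:coord}

Put $\lambda_0=\frac{p+1}{p}\delta_\infty$ and $\lambda_{p+1}=0$, and consider the balayage equations
\[
2\lambda_k=\mathrm{Bal}(\lambda_{k-1}+\lambda_{k+1};E_k),\qquad k=1,\ldots,p.
\]
Iterating them from zero gives increasing sequences of measures with masses at most $(p+1-k)/p$. The limit is a solution,
with $|\lambda_k|=(p+1-k)/p$ and $\supp\lambda_k=E_k$. It is the Nikishin equilibrium measure of \cite{GRS}.

Let $\mathcal P_k(z)=-\int\log|z-x|\ud\lambda_k(x)$ for $k\geq1$, let $\mathcal P_0=0$, and put
\[
G_k=\mathcal P_k-\mathcal P_{k+1}+c_k,\qquad k=0,\ldots,p.
\]
We take $c_0=0$ and choose the other constants so that $G_{k-1}-G_k$ is the Green potential of
$\lambda_{k-1}+\lambda_{k+1}$ in $\overline\cee\setminus E_k$. Then the $G_k$ are continuous and
\begin{equation}\label{order}
G_{k-1}>G_k\ \text{ on }\cee\setminus E_k,\qquad G_{k-1}=G_k\ \text{ on }E_k.
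\end{equation}
The sum $G_{k-1}+G_k$ is harmonic near $E_k$. By reflection, $G(z^{(k)}):=G_k(z)$ is harmonic on $\err$ away from the
points at infinity. There $G_0=\log|z|+o(1)$ and $G_k=-\frac1p\log|z|+O(1)$ for $k\geq1$. Note also that $G_k$ is not
subharmonic in any neighborhood of a point of $E_k$.

Let $I$ be a band of $E_k$ and put $\omega_I=\lambda_k(I)>0$. Over a neighborhood of $I$, the sheets $k-1$ and $k$ form an
annulus. We denote by $u^*$ the composition of a function $u$ with the interchange of these two sheets. The flux of $G-G^*$
around the annulus is $4\pi\omega_I$. So there is a holomorphic function $s=s_I$ with
\begin{equation}\label{s}
G-G^*=2\omega_I\log|s|,
\end{equation}
normalized by $s=1$ at the right endpoint of $I$. By \eqref{order} and Hopf's lemma, $s$ maps the curve over $I$
diffeomorphically onto the unit circle. Hence for $r$ close to $1$ it is a conformal coordinate on an annulus
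$\mathbb A_I(r)=\{r<|s|<1/r\}$. We have $s^*=1/s$, and $|s|<1$ on sheet $k$.

The function $w=w_I=s+s^{-1}$ is the conformal map of the $z$-plane announced in the introduction. We always write
$w=\zeta+\zeta^{-1}$ with $|\zeta|\leq1$. Thus $\zeta=s$ on sheet $k$ and $\zeta=1/s$ on sheet $k-1$.

Choose open discs $\mathcal N_k\supset\Delta_k$ with real centers, consecutive ones being disjoint. Choose $r_0<1$ so
that the annuli $\mathbb A_I(r_0)$ are defined and pairwise disjoint, and $\Omega_I(r_0)\subset\mathcal N_k$ for
$I\subset E_k$. Given an admissible $r$, we fix
\[
r_0<\rho<r<q<\theta<1
\]
so that the \emph{collars} $\rho\leq|\zeta|\leq q$ contain no point of the corresponding $\supp\sigma_k$. The function
$(z-x)^{-1}-w'(x)/(w(z)-w(x))$ is holomorphic in both variables. Therefore
\begin{equation}\label{cauchy}
\widehat\sigma_k(z)-\widehat\nu_I(w(z))\quad\text{is holomorphic on }\overline{\Omega_I(\rho)}.
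\end{equation}

\subsection{Proof of Proposition~\ref{prop:torus}}\label{sec:torus}

Complex conjugation acts on each sheet and fixes the ovals. A holomorphic line bundle is called \emph{real} if conjugation
lifts to it. We call it \emph{twisted} if, in addition, its real vectors form a M\"obius band over each of the $g$ ovals.

\begin{lemma}\label{lem:bundle}
A twisted line bundle of degree $g$ has a one-dimensional space of holomorphic sections, and their divisor belongs to
$\mathcal D$.
\end{lemma}

\begin{proof}
There is a non-zero section by the Riemann--Roch theorem, and the real sections span all sections. A non-zero real section
vanishes on each oval, so it has one zero on each oval and no other zero. If there were two independent real sections,
some real combination would vanish at $\infty^{(0)}$, which lies on no oval.
\end{proof}

The lemma applies to $D+\mathfrak a_n$. It gives $\psi_n$, real analytic in $D$, with
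\[
(\psi_n)=D[n]-D-\mathfrak a_n,\qquad D[n]\in\mathcal D.
\]
It also shows that the divisors in $\mathcal D$ are non-special, so that the Abel map embeds $\mathcal D$ in the Jacobian.
The map $D\mapsto D[n]$ is a translation there, and hence an isometry of $\mathcal D$.

The space $\mathcal V_n=H^0(D+\mathfrak a_n+\mathfrak b)$ has dimension $p+1$. It contains $\psi_n,\ldots,\psi_{n-p}$,
which have different orders at $\infty^{(0)}$ and so form a basis. It also contains $z\psi_n-\psi_{n+1}$. This proves
\eqref{recpsi}.

For $z\in\cee$ let $\mathfrak f_z$ be the divisor of the $p+1$ points over $z$. The restriction map
\begin{equation}\label{fibre}
\mathcal V_n\longrightarrow\mathcal O(D)/\mathcal O(D-\mathfrak f_z)\quad\text{is an isomorphism,}
\end{equation}
because its kernel is isomorphic to $H^0(D+\mathfrak a_n-\infty^{(0)})=0$. Applied to $\mathcal V_{n+1}$, this shows that
$(z-z_0)\psi_n$ is not a combination of $\psi_{n+1},\ldots,\psi_{n+1-p}$, for any $z_0\in\cee$. Hence $b_{n,n-p}\neq0$.
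$\hfill\square$

\subsection{Two estimates on the torus}

Since $\mathfrak a_{n+p}=\mathfrak a_n+\mathfrak a_p$, we have
\begin{equation}\label{shift}
\psi_{n+p}(\cdot\,;D)=\psi_p(\cdot\,;D)\,\psi_n(\cdot\,;D[p]),\qquad \mathbf b_{n+p}(D)=\mathbf b_n(D[p]).
\end{equation}
So the maps $\mathbf b_n$ are bounded and Lipschitz, uniformly in $n$. In the same way, the compactness arguments below are
uniform in $n$.

\begin{remark}\label{rem:periodic}
Suppose that $Mp\,\omega_I\in\zet$ for an integer $M\geq1$ and all bands $I$. Then $e^{MpG}$ is the modulus of a
meromorphic function with divisor $-M\mathfrak a_p$. Indeed, the conjugate of $G$ has period $2\pi\omega_I$ around $I$ and
period zero along the ovals. Hence $D[Mp]=D$, and all matrices on the torus have period $Mp$.
\end{remark}

Fix a Riemannian metric on $\err$ and put $\varpi_D(\pt)=\prod_{\pt'\in D}\dist(\pt,\pt')$. The function $\log|\psi_n|-nG$
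vanishes at $\infty^{(0)}$. It is harmonic except for logarithmic singularities at $D[n]$, at $D$, and at the points
$\infty^{(k)}$, $k\geq1$, all with bounded coefficients. Representing it by the Green function of the compact surface
$\err$, we get $|\psi_n|\asymp e^{nG}\varpi_{D[n]}/\varpi_D$ over bounded sets of $z$. By \eqref{fibre} the divisors
$D[n],\ldots,D[n-p]$ have no common point. Hence the vector $\bpsi_n=(\psi_n,\ldots,\psi_{n-p})^T$ satisfies
\begin{equation}\label{growth}
\|\bpsi_n\|\asymp e^{nG}/\varpi_D
\end{equation}
over bounded sets of $z$, uniformly in $n$ and $D$.

\begin{lemma}\label{lem:window}
There is an $L$ such that $|D-D'|\leq C\sum_{j=0}^L|\mathbf b_{n+j}(D)-\mathbf b_{n+j}(D')|$ for all $n$, $D$, $D'$.
\end{lemma}

\begin{proof}
By \eqref{recpsi}, the Laurent coefficients of $\psi_{n+1}/\psi_n$ at $\infty^{(0)}$ are polynomials in the $b_{i,j}$.
Since $\psi_0=1$, the $b_{i,j}$ determine all $\psi_n$. By \eqref{fibre}, each point of $D$ is a pole of some $\psi_n$, so
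they determine $D$.

If all $b_{i,j}$ have zero derivative along a tangent vector of $\mathcal D$, then so do all $\psi_n$. But a simple pole that
moves with non-zero velocity gives a double pole of the derivative. So the tangent vector is zero.

Thus $D\mapsto(b_{i,j}(D))$ is an injective immersion. By compactness, finitely many entries already give an embedding.
By \eqref{shift} we may translate these entries by any multiple of $p$.
\end{proof}

\section{Jacobi matrices with slowly varying weights}\label{sec:jacobi}

In this section $\nu$ is a positive measure with infinite compact support in $\mathcal E(q)\cap\er$. Let $\mathcal U$ be
the real Banach space of functions
\[
U(w)=U^+(\zeta)+U^+(1/\zeta),\qquad U^+(\zeta)=\sum_{j\geq1}c_j\zeta^j,\quad c_j\in\er,\qquad
\|U\|=\sum_{j\geq1}|c_j|r^{-j}.
\]
They are holomorphic in $\mathcal E(r)$, and $|U|\leq2\|U\|$ on its closure.

Let $P_j$ be the orthonormal polynomials of $e^U\nu$ and let $J$ be its Jacobi matrix:
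\[
wP_j=\alpha_{j+1}P_{j+1}+\beta_jP_j+\alpha_jP_{j-1},\qquad j\geq0,\quad\alpha_0=0.
\]
All these objects depend on $U$, and the constants below do not. Put $R_j(w)=\int P_j(x)(w-x)^{-1}e^{U(x)}\ud\nu(x)$ and
\[
f_j^+=\frac{\alpha_{j+1}R_{j+1}}{R_j},\qquad f_j^-=\frac{\alpha_jP_{j-1}}{P_j},\qquad
\Gamma_j=P_jR_j=\frac1{w-\beta_j-f_j^+-f_j^-}.
\]
The entries of $(w-J)^{-1}$ are $P_iR_j$ for $i\leq j$. We measure the deviation from the free matrix $J_0$ by
\[
\kappa_j=|\alpha_j-1|+|\beta_j|,\qquad\delta_j=\sum_{i\geq0}q^{|i-j|}\kappa_i .
\]

\begin{lemma}\label{lem:weyl}
For $|\zeta|\leq q$ we have $f_j^\pm=\zeta+O(\delta_j)$ and $\Gamma_j=(\zeta^{-1}-\zeta)^{-1}+O(\delta_j)$.
\end{lemma}

\begin{proof}
The function $f_j^+/\alpha_{j+1}^2$ is the corner entry of the resolvent of the block of $J$ with indices $>j$. This
resolvent is bounded for $|\zeta|\leq q$, and the first column of $(w-J_0)^{-1}$ is $(\zeta,\zeta^2,\ldots)^T$. The resolvent
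identity gives the estimate for $f_j^+$. For $f_j^-$, use the block with indices $<j$ in reverse order, completed by a
direct summand $J_0$; the junction is accounted for by $\kappa_0\geq1$. The estimate for $\Gamma_j$ follows because
$\Gamma_j$ is bounded.
\end{proof}

\subsection{A conservation law}

We use the energy density of \cite{KS},
\[
e_j=\tfrac12\beta_j^2+\alpha_j^2-1-\log\alpha_j^2\quad(j\geq1),\qquad e_0:=1.
\]
It satisfies
\begin{equation}\label{ekappa}
c\kappa_j^2\leq e_j\quad(j\geq0),\qquad e_j\leq C(1+|\log\alpha_j|)\kappa_j^2\quad(j\geq1).
\end{equation}
Also, $\alpha_j^2$ is a ratio of squared norms of monic orthogonal polynomials. Their extremal property gives
\begin{equation}\label{logalpha}
|\log\alpha_j(U)-\log\alpha_j(U')|\leq2\|U-U'\|.
\end{equation}
We denote by $\partial_V$ the derivative with respect to $U$ in the direction $V\in\mathcal U$.

\begin{lemma}\label{lem:flux}
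For $j\geq1$ we have $\partial_Ve_j=\phi_j-\phi_{j-1}$, where
\[
\phi_j=\frac1{2\pi i}\oint_{\partial\mathcal E(q)}V\,(f_j^+-\zeta)(f_j^-+\beta_j-\zeta)\,\Gamma_j\ud w .
\]
In particular, $|\phi_j|\leq C\|V\|\delta_j^2$ for all $j\geq0$.
\end{lemma}

\begin{proof}
Differentiating the orthogonality relations of the monic polynomial $\pi_j$ gives
\begin{equation}\label{dpi}
\partial_V\pi_j=-\sum_{i<j}P_i\int V\pi_jP_i\,e^U\ud\nu,\qquad \partial_V\log\|\pi_j\|^2=V(J)_{j,j}.
\end{equation}
Put $v_j=V(J)_{j,j}$, $u_j=\alpha_jV(J)_{j,j-1}$ and $t_j=\alpha_j\alpha_{j+1}V(J)_{j+1,j-1}$, with $u_0=t_0=0$. From
\eqref{dpi} we get the Toda equations
\[
\partial_V\log\alpha_j^2=v_j-v_{j-1},\qquad\partial_V\beta_j=u_{j+1}-u_j .
\]
The $(j,j-1)$ entry of $V(J)J=JV(J)$ reads $\alpha_j^2(v_j-v_{j-1})=t_j-t_{j-1}+u_j(\beta_j-\beta_{j-1})$. Hence
$\partial_Ve_j=\tilde\phi_j-\tilde\phi_{j-1}$ with $\tilde\phi_j=\beta_ju_{j+1}+t_j-v_j$. By Cauchy's formula,
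$\tilde\phi_j$ is the contour integral of $V$ against
\[
(\beta_jf_j^++f_j^+f_j^--1)\Gamma_j=(f_j^+-\zeta)(f_j^-+\beta_j-\zeta)\Gamma_j-\zeta .
\]
The last term does not depend on $j$. The bound follows from Lemma~\ref{lem:weyl}.
\end{proof}

\subsection{A monotonicity formula}

Let $\chi(x)=\int_{-\infty}^x\theta^{|t|}\ud t$. For real $m\geq0$ define the local energy and the tail energy
\[
\Lambda(U,m)=\sum_{j\geq0}\theta^{|j-m|}e_j(U),\qquad\mathcal H(U,m)=\sum_{j\geq0}\chi(j-m)e_j(U)\in(0,\infty].
\]
Clearly $\Lambda\leq C\mathcal H$. By the Cauchy--Schwarz inequality, \eqref{ekappa} and $q<\theta$,
\begin{equation}\label{deltaLambda}
\sum_{j\geq0}\theta^{|j-m|}\delta_j(U)^2\leq C\Lambda(U,m).
\end{equation}

\begin{proposition}\label{prop:mono}
Assume that $e_j(0)=O(j)$. There is a $\gamma>0$ such that every path $[m_0,\infty)\ni m\mapsto W_m\in\mathcal U$ that is
piecewise linear, with Lipschitz constant at most $\gamma$, satisfies
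\begin{equation}\label{mono}
\frac12\int_{m_0}^\infty\Lambda(W_m,m)\ud m\leq\mathcal H(W_{m_0},m_0)\leq\frac32\int_{m_0}^\infty\Lambda(W_m,m)\ud m.
\end{equation}
Here infinite values are allowed, and $\gamma$ depends only on $\supp\nu$ and the radii. Consequently
\begin{equation}\label{cone}
\mathcal H(U',m')\leq3\,\mathcal H(U,m)\qquad\text{if }\|U'-U\|\leq\gamma(m'-m).
\end{equation}
\end{proposition}

\begin{proof}
Fix $T>m_0$. Let $\tilde m$ be an affine function of $m\in[m_0,T]$ with $\tilde m\geq m$ and $\tilde m(T)=T$. Put
\[
h(m)=\sum_{j\geq0}\big(\chi(j-m)-\chi(j-\tilde m)\big)e_j(W_m),\qquad\text{so that }h(T)=0.
\]
By \eqref{logalpha} this series and its derivative converge exponentially. We differentiate, insert
Lemma~\ref{lem:flux} and sum by parts. The resulting coefficient of $\phi_j$ is $O(\theta^{|j-m|}+\theta^{|j-\tilde m|})$,
also for $j=0$. So \eqref{deltaLambda} gives
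\[
h'(m)=-(1+\varepsilon_1)\Lambda(W_m,m)+(\tilde m'+\varepsilon_2)\Lambda(W_m,\tilde m),\qquad|\varepsilon_i|\leq C\gamma .
\]
Choose $\gamma$ so that $C\gamma\leq\frac12$.

For $\tilde m=2T-m$ the last term is non-positive. Hence
$\frac12\int_{m_0}^T\Lambda(W_m,m)\ud m\leq h(m_0)\leq\mathcal H(W_{m_0},m_0)$.

For $\tilde m=(m+T)/2$ the last term is non-negative. Hence $h(m_0)\leq\frac32\int_{m_0}^T\Lambda(W_m,m)\ud m$, and $h(m_0)$
increases to $\mathcal H(W_{m_0},m_0)$ as $T\to\infty$.

This proves \eqref{mono}. For \eqref{cone}, apply it to the path that goes linearly from $U$ to $U'$ and then stays constant.
\end{proof}

\subsection{Dependence of the polynomials on the weight}

The function $\zeta^jP_j$ has no zeros in $|\zeta|\leq r$ and is positive at $\zeta=0$. Put
\begin{equation}\label{eta}
\eta_j(U)=\log(\zeta^jP_j)+U^+(\zeta),
\end{equation}
an element of the disc algebra of $|\zeta|\leq r$ with the supremum norm. For real $m$ we define $\eta_m(U)$ by linear
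interpolation between consecutive integers.

\begin{lemma}\label{lem:eta}
Assume that $\nu\in\mathrm{KS}([-2,2])$. On the convex set $\{(U,m):m\geq M,\ \|U\|\leq\gamma m/2\}$, the Lipschitz constant
of $(U,m)\mapsto\eta_m(U)$ tends to zero as $M\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{KS} and \eqref{ekappa}, $\sum e_j(0)<\infty$. By \eqref{cone}, $\mathcal H(U,m)\leq3\mathcal H(0,m/2)\to0$ on the
given set. So $\delta_j(U)\to0$ uniformly for $|j-m|\leq1$. Lemma~\ref{lem:weyl} and the maximum principle give
$\eta_j-\eta_{j-1}=\log(\alpha_j\zeta/f_j^-)=O(\delta_j)$.

Next let $|\zeta|=r$ and $V_w(x)=V(x)/(w-x)$. By \eqref{dpi} and the Christoffel--Darboux formula,
\[
\partial_V\log P_j(w)=-\tfrac12V(J)_{j,j}-\alpha_jV_w(J)_{j,j-1}+f_j^-(w)V_w(J)_{j,j}.
\]
Write the matrix entries as integrals of $\Gamma_j$ and $f_j^-\Gamma_j$ over $\partial\mathcal E(q)$. By
Lemma~\ref{lem:weyl}, the right hand side equals, up to $O(\delta_j\|V\|)$,
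\[
\int_0^{2\pi}V(2\cos t)\Big(\frac{\zeta-\cos t}{w-2\cos t}-\frac12\Big)\frac{\ud t}{2\pi}
=-\frac12\int_0^{2\pi}\frac{(1-\zeta^2)\,V(2\cos t)}{1-2\zeta\cos t+\zeta^2}\,\frac{\ud t}{2\pi}=-V^+(\zeta).
\]
Thus $\partial_V\eta_j=O(\delta_j\|V\|)$.
\end{proof}

\section{From the measures to the recurrence coefficients}\label{sec:direct}

In this section we prove the following statement.

\begin{proposition}\label{prop:direct}
If $(a)$ holds and $r$ is admissible, then $(c)$ holds with $\epsilon\preceq\mathsf k$.
\end{proposition}

Under $(a)$ each $\nu_I$ belongs to $\mathrm{KS}([-2,2])$, since $w_I$ is bi-Lipschitz. So Section~\ref{sec:jacobi} applies
to every band, and we take the smallest of the constants $\gamma$.

\subsection{The second kind functions}

Starting from a polynomial $\Psi_0$, define
\begin{equation}\label{second}
\Psi_k(z)=\int\frac{\Psi_{k-1}(x)}{z-x}\ud\sigma_k(x),\qquad k=1,\ldots,p.
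\end{equation}
By Liouville's theorem, $\Psi_k$ is the only function that is holomorphic off $\supp\sigma_k$, vanishes at infinity, and
satisfies
\begin{equation}\label{jump}
\Psi_k-\widehat\sigma_k\Psi_{k-1}\quad\text{is holomorphic in }\mathcal N_k.
\end{equation}
The orthogonality relations \eqref{ortho} for $\Psi_0$ are equivalent to
\begin{equation}\label{decay}
\Psi_k(z)=O(z^{-n_k-1}),\qquad z\to\infty,\quad k=1,\ldots,p,
\end{equation}
see \cite{GRS}. Indeed, if \eqref{decay} holds for the indices less than $k$, then Fubini's theorem and
$n_1\geq\cdots\geq n_k$ give $\int x^l\Psi_0\ud\mu_k=(-1)^{k-1}\int x^l\Psi_{k-1}\ud\sigma_k$ for $l<n_k$. We write
$\Psi_{n,k}$ for the functions obtained from $\Psi_0=Q_n$.

\subsection{The choice of the degrees and the weights}

Let $\eta=(\eta_I)$ be a family of functions in the disc algebra of $|\zeta|\leq r$, with real coefficients. We claim that
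there are harmonic functions $H$ on $\err\setminus\bigcup\overline{\mathbb A_I(r)}$ and $H_I$ on $\mathbb A_I(\rho)$ such
that $H(\infty^{(0)})=0$ and
\begin{equation}\label{additive}
H-H_I=\begin{cases}\ \ \Re\eta_I(1/s),&1/r<|s|<1/\rho,\\ -\Re\eta_I(s),&\rho<|s|<r.\end{cases}
\end{equation}
After multiplying the right hand side by a cutoff function, this becomes a Poisson equation on $\err$. It is solvable
because the right hand side has zero flux. The solution is unique, hence invariant under conjugation, and it is bounded by
$C\|\eta\|$. The Laurent expansion of $H_I$ can be written uniquely as
\begin{equation}\label{HI}
H_I=\ell_I\log|s|-\Re U_I^+(1/s)+(\text{a harmonic function invariant under }s\mapsto1/s),
\end{equation}
with $\ell_I\in\er$ and $U_I\in\mathcal U$ holomorphic in $\mathcal E(\rho)$. The linear map
$\mathcal L:\eta\mapsto(\ell_I,U_I)_I$ is bounded.

For large $n$ we now look for a fixed point of
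\[
\mathcal F_n:\ (\ell_I,U_I)_I\longmapsto\mathcal L\big((\eta_{n\omega_I+\ell_I}(U_I))_I\big),
\]
where \eqref{eta} is formed with the measure $\nu_I$. Lemma~\ref{lem:eta} applies on the ball $|\ell_I|,\|U_I\|\leq cn$ if
$c$ is small. It shows that $\mathcal F_n$ has Lipschitz constant $o(1)$ there, that $\mathcal F_n(0)=o(n)$, and that
$\mathcal F_{n+1}-\mathcal F_n=o(1)$. By the contraction principle there is a unique fixed point $(\ell_I(n),U_I(n))_I$ in
the ball. It is $o(n)$ and its increments are $o(1)$. With $m_I(n)=n\omega_I+\ell_I(n)$ we thus have
\begin{equation}\label{slow}
m_I(n+1)-m_I(n)\to\omega_I,\qquad\|U_I(n+1)-U_I(n)\|\to0.
\end{equation}
The function $H$ that belongs to the fixed point is $o(n)$.

Define a path that equals $U_I(n)$ on the first half of $[m_I(n),m_I(n+1)]$ and moves linearly to $U_I(n+1)$ on the second
half. By \eqref{slow} its Lipschitz constant is eventually less than $\gamma$. So \eqref{deltaLambda}, \eqref{mono} and
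\eqref{cone} give, for large $N$,
\[
\sum_{n\geq N}\delta_{\lfloor m_I(n)\rfloor}(U_I(n))^2\leq C\,\mathcal H(U_I(N),m_I(N))\leq C\,\mathcal H(0,m_I(N)/2).
\]
By \eqref{ekappa} it follows that, for any $c>0$,
\begin{equation}\label{epsdirect}
\varepsilon_n:=e^{-cn}+\sum_I\delta_{\lfloor m_I(n)\rfloor}(U_I(n))\quad\text{satisfies}\quad\varepsilon\preceq\mathsf k.
\end{equation}

\subsection{A boundary value problem on $\err$}

Fix a large $n$. For a band $I\subset E_k$ write $m=\lfloor m_I(n)\rfloor$ and $U=U_I(n)$, and let $P_m,R_m$ belong to
$e^U\nu_I$.

Only finitely many points $t\in\supp\sigma_k$ lie outside the sets $\Omega_I(r)$, $I\subset E_k$. Around each of them we
take a small closed disc in $\mathcal N_k$, disjoint from the other such discs and from the sets
$\overline{\Omega_I(\rho)}$. We lift it to the sheets $k-1$ and $k$, and we use the notation $u^*$ on this pair of discs as
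well. Let $\mathcal Y\subset\err$ be the union of all lifted discs and of the annuli $\overline{\mathbb A_I(r)}$. Put
$\Sigma=\partial\mathcal Y$ and $\mathcal X=\err\setminus\mathcal Y$.

A holomorphic function $F$ on $\mathcal Y$ produces local solutions of \eqref{jump}, as follows. On $\mathbb A_I(r)$ write
$F=a(w)+b(w)/s$, so that $b=(F-F^*)/(s^{-1}-s)$, and set
\begin{equation}\label{locband}
(\Psi_{k-1},\Psi_k)=a\,(P_m,e^{-U}R_m)+b\,\alpha_m(P_{m-1},e^{-U}R_{m-1})\quad\text{in }\Omega_I(r).
\end{equation}
This satisfies \eqref{jump} by \eqref{cauchy}. In the disc around $t$, set
\begin{equation}\label{locmass}
(\Psi_{k-1},\Psi_k)=F(z^{(k-1)})\,(z-t,\,0)+F(z^{(k)})\Big(\frac1{\sigma_k(\{t\})},\,\frac1{z-t}\Big).
\end{equation}

Define a function $\Theta$ near $\Sigma$ by
\[
\Theta=\begin{cases}P_m&\text{on sheet }k-1,\\ e^{-U}R_m&\text{on sheet }k,\end{cases}\quad\text{near }\partial\mathbb A_I(r),
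\qquad
\Theta=\begin{cases}z-t&\text{on sheet }k-1,\\ (z-t)^{-1}&\text{on sheet }k,\end{cases}\quad\text{near the discs.}
\]
Let $\Psi(z^{(k)})=\Psi_k(z)$. Then the boundary values of \eqref{locband} and \eqref{locmass} on $\Sigma$ have the form
\begin{equation}\label{match}
\Psi=\Theta\,(F+\varrho_1F+\varrho_2F^*).
\end{equation}
On $\partial\mathbb A_I(r)$ we have $\varrho_1,\varrho_2=O(\delta_m)$. This follows from Lemma~\ref{lem:weyl}, since
$\alpha_mP_{m-1}/P_m=f_m^-$ and $\alpha_mR_{m-1}/R_m=w-\beta_m-f_m^+$. On the circles around $t$ we have $\varrho_1=0$,
while $\varrho_2$ is bounded on sheet $k-1$ and zero on sheet $k$.

Suppose now that $\Psi$ is meromorphic on $\mathcal X$ with $(\Psi)\geq-\mathfrak a_{n+j}+\mathfrak b$, that $F$ is holomorphic
inside $\mathcal Y$, and that their $L^2$ boundary values satisfy \eqref{match}. Then \eqref{locband} and \eqref{locmass}
continue the restrictions $\Psi_k$ across $\Sigma$. The resulting functions satisfy \eqref{jump}, and they satisfy
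\eqref{decay} for the index $n+j$. Moreover $\Psi_0$ is a polynomial of degree at most $n+j$. So if its degree is exactly
$n+j$, then $\Psi_0$ is a multiple of $Q_{n+j}$.

\subsection{The model problem}

We first take $j=0$ and replace \eqref{match} by $\Psi=\Theta F$. The solutions are the holomorphic sections of a real line
bundle.

Along $\partial\Omega_I(r)$ the winding numbers of $P_m$ and $R_m$ are $m$ and $-m-1$. So each of the $g+p$ bands contributes
$1$ to the degree of the bundle. The pairs of discs contribute $0$, and the divisor $\mathfrak a_n-\mathfrak b$ contributes
$-p$. The degree is therefore $g$.

Consider the product of the values of $\Theta$ at the points where an oval crosses $\Sigma$. The discs give positive factors.
The band to the left of the gap gives $e^{-U}\Gamma_m>0$, and the band to the right gives $e^{-U}\Gamma_m<0$. So the bundle
is twisted.

By Lemma~\ref{lem:bundle} there is a solution $(\Psi^0,F^0)$, with a divisor $D'\in\mathcal D$. We define $D_n\in\mathcal D$
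by $D_n[n]=D'$.

Next we estimate $F^0$. Put $\Xi=nG+H$ off the annuli. By \eqref{s} and \eqref{HI},
\[
nG+H_I=m_I(n)\log|s|-\Re U^+(1/s)+S\quad\text{on }\mathbb A_I(\rho),
\]
where $S$ is harmonic and $S^*=S$. On the discs we put $S=\Xi$. Let $\tilde\eta=\eta_m(U)-\eta_{m_I(n)}(U)$, which is $o(1)$
by Lemma~\ref{lem:eta}. From \eqref{eta}, \eqref{additive} and $R_m=\Gamma_m/P_m$ we find
\[
\log|\Theta|-\Xi+S=(m-m_I(n))\log|s|+\begin{cases}\ \ \Re\tilde\eta(1/s),&1/r<|s|<1/\rho,\\
-\Re\tilde\eta(s)+\log|\Gamma_m|,&\rho<|s|<r.\end{cases}
\]
Thus $\log|\Theta|-\Xi+S$ is harmonic and bounded, uniformly in $n$, on a fixed strip of $\mathcal X$ along $\Sigma$. Near the
discs this is obvious.

Consider the function that equals $\log|F^0|-S$ on $\mathcal Y$ and $\log|\Psi^0|-\Xi$ on $\mathcal X$. Subtract from it, in
the strip, $\log|\Theta|-\Xi+S$ times a cutoff function that equals $1$ near $\Sigma$. The result has no jump on $\Sigma$.
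Its Laplacian consists of masses $2\pi$ at the points of $D'$, bounded masses at the points $\infty^{(k)}$, and a bounded
density. As in the proof of \eqref{growth}, we conclude that for some constant $c_n>0$
\begin{equation}\label{F0}
|F^0|\asymp c_n\,e^S\,\varpi_{D'}\qquad\text{on }\mathcal Y.
\end{equation}

\subsection{Proof of Proposition~\ref{prop:direct}}

Let $-p\leq j\leq L+2$, with $L$ from Lemma~\ref{lem:window}. Substitute $\Psi=\Psi^0u$ on $\mathcal X$ and $F=F^0u$ on
$\mathcal Y$. Then $u$ has to be a section of $\mathcal O(D'+\mathfrak a_{n+j}-\mathfrak a_n)$, holomorphic off $\Sigma$, and
\eqref{match} becomes
\begin{equation}\label{ujump}
u_{\rm out}-u_{\rm in}=\mathcal Ku_{\rm in}:=\varrho_1u_{\rm in}+\varrho_2\frac{F^{0*}}{F^0}\,u_{\rm in}^* .
\end{equation}
We use the norm $\|u\varpi_{D'}\|_{L^2(\Sigma)}$. By \eqref{F0}, $\|\mathcal K\|=O(\varepsilon_n)$. On the annuli this holds
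because $S^*=S$. On a disc of sheet $k-1$ it holds because $S^*-S=-n(G_{k-1}-G_k)+o(n)\leq-cn$, by \eqref{order}.

The bundle $\mathcal O(D'+\mathfrak a_{n+j}-\mathfrak a_n-\infty^{(0)})$ has degree $g-1$ and, by Lemma~\ref{lem:bundle}, no
sections. Such a bundle has a Cauchy (Szeg\H{o}) kernel, with a single simple pole on the diagonal, which depends
analytically on the bundle \cite[Ch.~2]{Fay}. The corresponding integral $\mathcal Cv$ over $\Sigma$ is a section with jump
$v$. The divisor $D'$ ranges over a compact set and $\mathfrak a_{n+j}-\mathfrak a_n$ over a finite set. So the boundary value
operators of $\mathcal C$ are bounded in our norm, uniformly in $n$.

The function $u^0=\psi_{n+j}(\cdot\,;D_n)/\psi_n(\cdot\,;D_n)$ is a section without a jump, and its norm is bounded. For large
$n$ we solve $u=u^0+\mathcal C\mathcal Ku_{\rm in}$ by a Neumann series. This gives a solution of \eqref{ujump} with
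$u=u^0+O(\varepsilon_nz^{j-1})$ in a fixed neighborhood of $\infty^{(0)}$. Hence $\Psi^0u$ is a multiple of $Q_{n+j}$ on
sheet $0$, and the factor does not depend on $j$. Therefore
\[
\frac{Q_{n+j}(z)}{Q_n(z)}=\frac{\psi_{n+j}(z^{(0)};D_n)}{\psi_n(z^{(0)};D_n)}\,\big(1+O(\varepsilon_n)\big)
\]
on a fixed large circle. The coefficients in \eqref{rec} and in \eqref{recpsi} are the same polynomials in finitely many
Laurent coefficients of these ratios. Thus
\begin{equation}\label{window}
\sum_{j=0}^{L+1}|\mathbf a_{n+j}-\mathbf b_{n+j}(D_n)|\leq C\varepsilon_n .
\end{equation}
Lemma~\ref{lem:window} now gives $|D_{n+1}-D_n|\leq C(\varepsilon_n+\varepsilon_{n+1})$, and the proposition follows from
\eqref{epsdirect}. $\hfill\square$

\section{From the recurrence coefficients to the measures}\label{sec:inverse}

In this section we prove the converse.

\begin{proposition}\label{prop:inverse}
If $(c)$ holds, then $(a)$ holds, and $\mathsf k\preceq\epsilon$ for every admissible $r$.
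\end{proposition}

We regard a solution of \eqref{rec} as a sequence of vectors $\y(n)=(y_n,\ldots,y_{n-p})^T$, $n\geq n_0$, with
$\y(n+1)=C_n(z)\y(n)$. We take $n_0$ so large that the companion matrices $C_n$ are invertible. We put
\[
\tilde\epsilon_n=\vartheta^n+\sum_j\vartheta^{|n-j|}\epsilon_j,
\]
where $\vartheta<1$ may depend on the compact set of $z$ under consideration. Then $\tilde\epsilon\preceq\epsilon$.

\subsection{Solutions of slow growth}

By \eqref{fibre}, the basis $\psi_n,\ldots,\psi_{n-p}$ identifies $\cee^{p+1}$ with the dual of
$\mathcal O(D)/\mathcal O(D-\mathfrak f_z)$. Evaluation at $z^{(j)}$ corresponds to $\bpsi_n(z^{(j)})$. For $z\notin E_k$ this
space is the direct sum of the parts coming from the sheets $j<k$ and from the sheets $j\geq k$. Let $\Pi^k_n(z;D)$ be the
projection onto the second part. It is holomorphic in $z\in\cee\setminus E_k$ and Lipschitz in $D$, and its range and kernel
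are invariant under \eqref{recpsi}. We abbreviate $\Pi^k_n=\Pi^k_n(z;D_n)$ and put $\Pi_n^0=\mathrm{Id}$, $\Pi^{p+1}_n=0$.

\begin{lemma}\label{lem:dich}
For $1\leq k\leq p$ and $z\notin E_k$ there is a space $\mathcal S^k(z)$ of solutions, of dimension $p+1-k$ and holomorphic in
$z$, such that
\[
\limsup_n\tfrac1n\log\|\y(n)\|\leq G_k(z)\ \text{ if }\y\in\mathcal S^k(z),\qquad
\liminf_n\tfrac1n\log\|\y(n)\|\geq G_{k-1}(z)\ \text{ if }\y\notin\mathcal S^k(z).
\]
Let $z$ range over a compact subset of $\cee\setminus E_k$. Then the space $\mathcal S^k_n=\{\y(n):\y\in\mathcal S^k\}$ makes an
angle $O(\tilde\epsilon_n)$ with $\ran\Pi^k_n$. If $\y\notin\mathcal S^k(z)$ depends continuously on $z$, then $\y(n)$ makes an
angle $O(\tilde\epsilon_n)$ with $\ker\Pi^k_n$.

The first growth estimate also holds for the space $\mathcal S^0$ of all solutions, and the second one for
$\mathcal S^{p+1}=\{0\}$.
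\end{lemma}

\begin{proof}
This is the roughness of exponential dichotomies \cite{Cop}; we give the argument. Fix $z_0\notin E_k$ and
$G_k(z_0)<\xi<\xi'<G_{k-1}(z_0)$.

On a small circle around $z_0$ that avoids the endpoints of all bands, the normalized vectors $\bpsi_n(z^{(j)})$ form a
uniformly well conditioned basis, by \eqref{fibre}. By \eqref{growth} and \eqref{order}, a product of $l$ consecutive
companion matrices of \eqref{recpsi} has norm $O(e^{lG_k})$ on the range of the projection. Its inverse has norm
$O(e^{-lG_{k-1}})$ on the kernel. The maximum principle carries these bounds inside the circle, with the extreme values of
$G_k$ and $G_{k-1}$ on the circle in the exponents.

Write $C_n$ in blocks $C^{ij}_n$ with respect to the splittings $\ker\Pi^k\oplus\ran\Pi^k$ at $n$ and $n+1$. Then
$C_n^{12},C_n^{21}=O(\epsilon_n)$. Fix a large $l$. Since $\epsilon_n\to0$, for large $n$ and $z$ near $z_0$ the products of $l$
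consecutive blocks $C^{22}$ have norm at most $e^{l\xi}$. The inverses of the products of $l$ consecutive blocks $C^{11}$ have
norm at most $e^{-l\xi'}$.

The graphs of maps $X_n:\ran\Pi_n^k\to\ker\Pi_n^k$ are invariant if
\[
X_n=(C_n^{11})^{-1}\big(X_{n+1}C_n^{22}+X_{n+1}C_n^{21}X_n-C_n^{12}\big).
\]
The linear part contracts at an exponential rate. So successive approximation gives, for large $n$, a holomorphic solution
with $\|X_n\|\leq C\sum_{j\geq0}\vartheta^j\epsilon_{n+j}$. These graphs define $\mathcal S^k$.

Write $\y=(\y^1,\y^2)$ and $\mathbf x=\y^1-X_n\y^2$. The recurrence becomes triangular:
\[
\mathbf x(n+1)=(C_n^{11}+O(\epsilon_n))\mathbf x(n),\qquad
\y^2(n+1)=(C_n^{22}+O(\epsilon_n))\y^2(n)+O(\epsilon_n)\mathbf x(n).
\]
If $\mathbf x\neq0$, variation of constants gives $\|\y^2(n)\|/\|\mathbf x(n)\|=O(\tilde\epsilon_n)$. The growth estimates follow
because $\xi$ and $\xi'$ were arbitrary. They also show that $\mathcal S^k$ does not depend on the choices made. The cases
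$k=0$ and $k=p+1$ need only one of the two blocks.
\end{proof}

The spaces $\mathcal S^k$ decrease with $k$. For non-real $z$, a solution in $\mathcal S^j\setminus\mathcal S^{j+1}$ satisfies
$\frac1n\log\|\y(n)\|\to G_j(z)$.

\subsection{Identification of the second kind functions}

For $n\geq p$ we have $\int\Psi_{n,k-1}\ud\sigma_k=0$ by \eqref{decay}. So the sequences $(\Psi_{n,k})_n$ satisfy \eqref{rec}
for large $n$. We denote these solutions by $\y_0,\ldots,\y_p$, and we put $\y_k'=\y_k-\widehat\sigma_k\y_{k-1}$. Both
$\y_{k-1}$ and $\y_k'$ are holomorphic in $\mathcal N_k$.

\begin{lemma}\label{lem:ident}
Let $1\leq k\leq p$.
\begin{enumerate}
\item[$(i)$] We have $E_k\subset\supp\sigma_k$, and $\supp\sigma_k$ has no accumulation points outside $E_k$.
\item[$(ii)$] For every $z\in\mathcal N_k$, the solutions $\y_{k-1},\y_k'$ lie in $\mathcal S^{k-1}$ and form a basis of
$\mathcal S^{k-1}/\mathcal S^{k+1}$.
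\item[$(iii)$] For $z\in\mathcal N_k\setminus\supp\sigma_k$ and $j\in\{k-1,k\}$ we have
$\y_j\in\mathcal S^j\setminus\mathcal S^{j+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a solution $\y\not\equiv0$ that is holomorphic in $\cee\setminus\er$ and symmetric under conjugation. Call the largest
$j$ with $\y(z)\in\mathcal S^j(z)$ for all non-real $z$ its \emph{index}. Then $\frac1n\log\|\y(n)\|\to G_j$ almost everywhere.
Suppose that $\y$ extends holomorphically to a neighborhood of a real point $x$. The functions $\frac1n\log\|\y(n)\|$ are then
subharmonic and uniformly bounded above near $x$. By Fatou's lemma and the continuity of $G_j$, the function $G_j$ is
subharmonic near $x$. Hence $x\notin E_j$.

None of the $\y_k$ vanishes identically, since the supports are infinite. Let $j(k)$ be the index of $\y_k$. Since $\y_0$ is
entire, $j(0)=0$. Let $k\geq1$. The recurrence coefficients are bounded, so \eqref{second} gives $|\Psi_{n,k}(z)|\leq C^n$
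uniformly near infinity. As $G_0\to\infty$ there, $j(k)\geq1$. The previous paragraph then shows that
\[
\emptyset\neq E_{j(k)}\subset\supp\sigma_k\subset\Delta_k .
\]
Consecutive intervals are disjoint, so $j(k)\neq j(k-1)$. If $j(k)<j(k-1)$, then $\y_k'$ has index $j(k)$ and is holomorphic
near $E_{j(k)}$, which is impossible. So $j(k)$ is strictly increasing, and hence $j(k)=k$. In particular
$E_k\subset\supp\sigma_k$.

Near a point of $\mathcal N_k\setminus E_k$, choose a holomorphic linear functional $\ell$ with kernel containing $\mathcal S^k$
and with $\ell(\y_{k-1})\not\equiv0$. Then $\widehat\sigma_k=-\ell(\y_k')/\ell(\y_{k-1})$ is meromorphic there. This proves
$(i)$.

A product $\y_i\wedge\y_{i+1}\wedge\cdots\wedge\y_{i'}$ is holomorphic off $\Delta_i$, and entire if $i=0$. Indeed, near a point
of $\Delta_j$ with $j>i$ we may replace $\y_j$ by $\y_j'$. In particular $\det(\y_0(n),\ldots,\y_p(n))$ is entire. By
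\eqref{decay}, its column $0$ is $O(z^n)$ and its column $k$ is $O(z^{-n_k})$, so it is constant. The constant is not zero,
because the indices are distinct.

Thus on $\mathcal N_k$ the product $\y_{k-1}\wedge\y_k'\wedge(\y_{k+1}\wedge\cdots\wedge\y_p)$ never vanishes. Its last factor
represents $\mathcal S^{k+1}$, and $\y_{k-1},\y_k'\in\mathcal S^{k-1}$. Both facts hold for non-real $z$, and so everywhere in
$\mathcal N_k$ by continuity. This proves $(ii)$. Finally, off $\supp\sigma_k$ the solution $\y_k$ spans
$\mathcal S^k/\mathcal S^{k+1}$, and $(iii)$ follows.
\end{proof}

By $(i)$, admissible radii exist and each $\nu_I$ has infinite support. From now on we fix an admissible $r$ and a band
$I\subset E_k$.

\subsection{Reduction to a $2\times2$ problem}

Fix $\rho'\in(r_0,\rho)$. Multiply $\bpsi_n(\cdot\,;D_n)/\psi_n(\cdot\,;D_n)$ by the product of $s-s(\pt)$ over the points $\pt$ of
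$D_n[n]$ that lie in $\mathbb A_I(\rho')$. The result is holomorphic in this annulus, and we write it as
$\mathbf v_n(w)+s^{-1}\mathbf v_n'(w)$. By \eqref{fibre} and compactness, the vectors $\mathbf v_n,\mathbf v_n'$ are uniformly
bounded and uniformly independent on $\overline{\Omega_I(\rho)}$. They span the range of $\Pi_n^{k-1}-\Pi_n^{k+1}$.

By Lemma~\ref{lem:dich}, for large $n$ and $z\in\overline{\Omega_I(\rho)}$ we have
\[
\cee^{p+1}=\ker\Pi^{k-1}_n\oplus\cee\mathbf v_n\oplus\cee\mathbf v_n'\oplus\mathcal S_n^{k+1}.
\]
Let $\Phi_n(z):\cee^{p+1}\to\cee^2$ give the coordinates along $\mathbf v_n$ and $\mathbf v_n'$. This map is holomorphic, real for
real $z$, and uniformly bounded. It induces an isomorphism on $\mathcal S_n^{k-1}/\mathcal S_n^{k+1}$. Put
\[
Z_n=\big(\Phi_n\y_{k-1}(n),\ \Phi_n\y_k(n)\big).
\]
By Lemma~\ref{lem:ident}$(ii)$ and \eqref{cauchy},
\begin{equation}\label{Zjump}
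Z_n\begin{pmatrix}1&-\widehat\nu_I\\0&1\end{pmatrix}\quad\text{is holomorphic and invertible on }\overline{\Omega_I(\rho)}.
\end{equation}

On the collar $\rho\leq|\zeta|\leq q$, Lemmas~\ref{lem:dich} and \ref{lem:ident}$(iii)$ show that for $j\in\{k-1,k\}$ the
vector $\y_j(n)$ makes an angle $O(\tilde\epsilon_n)$ with the range of $\Pi_n^j-\Pi_n^{j+1}$. This range is the line spanned by
$\bpsi_n(z^{(j)};D_n)$. Denoting the first row of $Z_n$ by $(c_n,c_n')$, we obtain on the collar
\begin{equation}\label{Zasy}
Z_n=(\mathrm{Id}+O(\tilde\epsilon_n))\,M\diag(c_n,c_n'),\qquad M=\begin{pmatrix}1&1\\ \zeta&\zeta^{-1}\end{pmatrix},
\end{equation}
with $|c_n|\asymp\|\y_{k-1}(n)\|$ and $|c_n'|\asymp\|\y_k(n)\|$.

By \eqref{Zjump}, $\det Z_n$ has winding number zero. So $c_nc_n'$ has winding number $1$ around $\zeta=0$. Splitting the
Laurent series of the logarithms, we can write
\[
c_n=\pm\zeta^{-m_n}e^{h_n+B_n},\qquad c_n'=\pm\zeta^{m_n+1}e^{h_n'+B_n'},
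\]
where $m_n\in\zet$, the functions $h_n,h_n'$ are holomorphic in $|\zeta|<q$, and $B_n,B_n'\in\mathcal U$. Put $U_n=B_n-B_n'$.

The pair $(m_n,U_n)$ is read off from the logarithmic term and the negative Laurent coefficients of the harmonic function
$\log|c_n/c_n'|$. Since $\rho<r$, this operation is bounded for the supremum norm on the collar. For fixed $l$ and large $n$,
\eqref{growth} gives $\|\y_j(n+l)\|\asymp e^{lG_j}\|\y_j(n)\|$ on the collar, with constants that do not depend on $l$. By
\eqref{s}, $G_{k-1}-G_k=-2\omega_I\log|\zeta|$. We conclude that there is a constant $C_0$ such that, for every $l$ and all
$n\geq n_0(l)$,
\begin{equation}\label{drift}
|m_{n+l}-m_n-l\omega_I|+\|U_{n+l}-U_n\|\leq C_0 .
\end{equation}

\begin{lemma}\label{lem:compare}
There is a constant $C_1$ such that for all large $n$, all integers $m\geq1$ and all $U\in\mathcal U$, the Jacobi parameters of
$e^U\nu_I$ satisfy
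\[
\kappa_m(U)\leq C\exp\big(C_1(|m-m_n|+\|U-U_n\|)\big)\,\tilde\epsilon_n .
\]
\end{lemma}

\begin{proof}
Denote the right hand side by $\varepsilon$. Since $\kappa_m$ is bounded, we may assume that $\varepsilon$ is small. Put
\[
V=U-U_n,\qquad K=\begin{pmatrix}w&-1\\1&0\end{pmatrix},\qquad K_1=K^{m-m_n}e^{V^+(K)} .
\]
We have $KM=M\diag(\zeta^{-1},\zeta)$. So $K_1$ is holomorphic and invertible in $\mathcal E(r)$ and continuous up to the
boundary, where $\|K_1^{\pm1}\|\leq Ce^{C(|m-m_n|+\|V\|)}$. Let
\[
Z=e^{-B_n-V}K_1Z_n\diag(1,e^U),\qquad
Z^0=M\diag\big(\pm\zeta^{-m}e^{h_n-V^+(\zeta)},\ \pm\zeta^{m+1}e^{h_n'+V^+(\zeta)}\big),
\]
with the signs of $c_n$ and $c_n'$. If $C_1$ is large enough, \eqref{Zasy} gives $Z=(\mathrm{Id}+O(\varepsilon))Z^0$ on
$|\zeta|=r$.

Now consider the matrix formed with the measure $e^U\nu_I$,
\[
Y=\begin{pmatrix}P_m&R_m\\ \alpha_mP_{m-1}&\alpha_mR_{m-1}\end{pmatrix}.
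\]
By \eqref{Zjump}, $YZ^{-1}$ is holomorphic in $\mathcal E(r)$. The matrix $Y(Z^0)^{-1}$ is holomorphic outside $\mathcal E(r)$,
including at infinity. Its value there is diagonal and invertible. This follows from the fact that $P_j$ and $R_j$ have the
exact orders $\zeta^{-j}$ and $\zeta^{j+1}$, together with
\[
M^{-1}=\frac1{1-\zeta^2}\begin{pmatrix}1&-\zeta\\-\zeta^2&\zeta\end{pmatrix}.
\]
On $\partial\mathcal E(r)$ the two holomorphic matrices differ by a right factor $\mathrm{Id}+O(\varepsilon)$. The small norm
estimate for Riemann--Hilbert problems therefore gives $Y=\diag(x_1,x_2)(\mathrm{Id}+O(\varepsilon))Z^0$ on $|\zeta|=\rho$, with
non-zero constants $x_1,x_2$.

Dividing the second row of $Y$ by the first, we find on this circle
\[
f_m^-=\frac{x_2}{x_1}\big(\zeta+O(\varepsilon)\big),\qquad w-\beta_m-f_m^+=\frac{x_2}{x_1}\big(\zeta^{-1}+O(\varepsilon)\big).
\]
At $\zeta=0$ the left hand sides are $\alpha_m^2\zeta+O(\zeta^2)$ and $\zeta^{-1}-\beta_m+O(\zeta)$. Comparing coefficients, we
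get first $x_2/x_1=1+O(\varepsilon)$, and then $\beta_m=O(\varepsilon)$ and $\alpha_m^2=1+O(\varepsilon)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:inverse}}

Fix a large $l$. For large $i$, join the points $(m_{il},U_{il})$ by line segments. By \eqref{drift} this gives a path $W_m$,
$m\geq m_0$, with Lipschitz constant $\gamma'\leq2C_0/(l\omega_I)$. We choose $l$ so that $\gamma'<\gamma$ and
$e^{2C_1\gamma'}<\theta^{-1/4}$.

For an integer $j\in[m_{il},m_{(i+1)l})$ put $n(j)=il$. Then $n(j)\asymp j$, and each value is taken a bounded number of times.
Lemma~\ref{lem:compare} gives
\[
\kappa_j(W_m)\leq Ce^{C_1\gamma'|j-m|}\,\tilde\epsilon_{n(j)},\qquad j,m\geq m_0 .
\]
In particular $\alpha_j(W_j)\to1$. So \eqref{logalpha} yields $|\log\alpha_j(W_m)|\leq C(1+|j-m|)$ and $e_j(0)=O(j)$. Thus
Proposition~\ref{prop:mono} applies to $\nu_I$. Moreover, by \eqref{ekappa},
\[
\Lambda(W_m,m)\leq C\theta^{m/2}+C\sum_{j\geq m_0}\theta^{|j-m|/2}\,\tilde\epsilon_{n(j)}^2 .
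\]
For large $m$ we have $\|W_m\|\leq\gamma m$. Hence \eqref{cone} and \eqref{mono} give
\[
\sum_{j\geq2m}\kappa_j(0)^2\leq C\mathcal H(0,2m)\leq C\mathcal H(W_m,m)\leq C\int_m^\infty\Lambda(W_t,t)\ud t
\leq C\sum_{n\geq cm}\tilde\epsilon_n^2+Ce^{-cm}.
\]
Summing over the bands, we obtain $\mathsf k\preceq\tilde\epsilon\preceq\epsilon$.

By \eqref{KS}, each $\nu_I$ belongs to $\mathrm{KS}([-2,2])$. By Lemma~\ref{lem:ident}$(i)$, only finitely many points of
$\supp\sigma_k$ lie outside the sets $\Omega_I(r)$, $I\subset E_k$. Since the maps $w_I$ are bi-Lipschitz,
$\sigma_k\in\mathrm{KS}(E_k)$. $\hfill\square$

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:rate} and of Corollary~\ref{cor:exp}}\label{sec:end}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:rate}]
Propositions~\ref{prop:direct} and \ref{prop:inverse} show that $(a)$ and $(c)$ are equivalent.

Assume $(c)$. The maps $\mathbf b_n$ are uniformly Lipschitz, so
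$|\mathbf a_{n+j}-\mathbf b_{n+j}(D_n)|\leq C(\epsilon_n+\cdots+\epsilon_{n+j})$. Hence
$d_n\leq C\sum_{j\geq0}2^{-j}\epsilon_{n+j}$. This gives $(b)$, and $d\preceq\epsilon$. For the sequence $D_n$ of
Proposition~\ref{prop:direct} we obtain $d\preceq\mathsf k$.

Assume $(b)$, and let $D_n$ attain the infimum in the definition of $d_n$. Then \eqref{window} holds with $d_n$ in place of
$\varepsilon_n$. By Lemma~\ref{lem:window}, $\epsilon_n\leq C(d_n+d_{n+1})$. This gives $(c)$, and
Proposition~\ref{prop:inverse} gives $\mathsf k\preceq d$.

The last statement of Theorem~\ref{thm:rate} follows for $t>0$ by multiplying the tail estimates by $N^{t-1}$ and summing over
$N$. For $t=0$ it is immediate.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exp}]
Each of the two conditions implies one of the conditions of Theorem~\ref{thm:main}. So by Theorem~\ref{thm:rate}, $d_n$ decays
exponentially if and only if the Jacobi parameters of every $\nu_I$ converge exponentially.

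Damanik and Simon \cite[Theorems 1.3, 1.4 and 1.6]{DS} proved that this happens if and only if $\nu_I$ has finitely many mass
points outside $[-2,2]$ and equals $\sqrt{4-w^2}\,|u(\zeta)|^{-2}\ud w$ on $[-2,2]$. Here $u$ is holomorphic near the closed
unit disc, is real on the real axis, and has no zeros on the unit circle except possibly simple ones at $\pm1$.

Equivalently, the density on $[-2,2]$ is $(2+w)^{\pm1/2}(2-w)^{\pm1/2}$ times a positive real analytic function. This form is
preserved by the real analytic diffeomorphism $w_I$.
\end{proof}

\end{document}
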